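\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\E}{\mathbf E}
\newcommand{\W}{\mathcal W}
\newcommand{\La}{\Lambda}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\sfC}{\mathsf C}
\newcommand{\sfe}{\mathsf e}
\newcommand{\sfw}{\mathsf w}

\title[Ornstein--Zernike theory with quenched disorder]{Ornstein--Zernike theory for the random-cluster model with quenched disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

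\begin{document}

\begin{abstract}
We prove sharp Ornstein--Zernike asymptotics for the disorder-averaged two-point function of the random-cluster model on $\Z^d$, for $d\ge2$, $q\ge1$ and i.i.d.\ couplings of arbitrary law. The only assumption is exponential decay on average. For the random-bond Ising ferromagnet, the formula holds whenever the correlation length is finite, including at temperatures inside the Griffiths phase.

In dimensions two and three we also obtain the asymptotics of every integer moment. Any amount of disorder binds the replicas together, and the $k$-th moment carries the prefactor $|x|^{-(d-1)/2}$ rather than its $k$-th power.

The proof uses an expansion of the quenched weight of a cluster into positive local terms, which yields an exact renewal equation after averaging. It requires neither a domain Markov property for the averaged measure nor a mixing estimate that is uniform in the disorder.
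\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Away from criticality, the correlations of a lattice spin system are expected to decay exponentially, with a universal power-law correction. The prediction of Ornstein and Zernike (OZ) \cite{OZ} is that the two-point function behaves like $|x|^{-(d-1)/2}e^{-\tau(x)}$. This article deals with ferromagnets whose couplings are random, which we treat through the random-cluster model. The two-point function is then a random variable, and we are interested in its mean and its higher moments.

For constant couplings, the OZ formula was first proved at very high temperature \cite{AK,PL}. It was later obtained in the whole subcritical regime of Bernoulli percolation \cite{CCC,CI} and of the Ising model \cite{CIV03}. Campanino, Ioffe and Velenik \cite{CIV08} then treated the random-cluster model under an assumption of exponential decay, which was verified in \cite{DRT}; see \cite{OVs} for a survey. More recent works cover infinite-range interactions \cite{AOV} and finite connections in supercritical percolation \cite{AKh,FH}.

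Much less is known for random couplings. Between the critical temperature of the disordered model and that of the pure model with the largest possible couplings lies the \emph{Griffiths phase} \cite{Gri}, where the environment contains arbitrarily large ordered regions. For unbounded couplings, such regions exist at every temperature. Exponential decay of correlations has been established in parts of this phase \cite{OPR,DKP,ACCMM}, and the averaged correlation length was studied in \cite{CCFS}. To our knowledge, the correction to exponential decay had not been determined there. The closest result we know of concerns a random walk in a random potential \cite{IV}, where averaging produces a local self-attraction. In our setting the weight of a cluster depends on the whole environment, and the averaged measure does not satisfy the DLR equations \cite{Wou}. Moreover, the mean is dominated by environments which are atypical all along the cluster.

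The higher moments raise a further question. Derrida and Hilhorst \cite{DH} observed that the correlations of a random magnet are not concentrated around their mean. In the physics literature this is explained by an attraction between replicas, which should form a bound state in low dimension \cite{Kar,PS}. If so, $k$ replicas should travel as a single particle, and the $k$-th moment should itself obey the OZ law.

We prove the OZ formula for the mean in every dimension, and we confirm the bound-state picture for all integer moments in dimensions two and three.

\subsection{Definition of the model}

We refer to \cite{Grim} for background. Fix $d\ge2$, $q\ge1$ and a probability measure $\nu\ne\delta_0$ on $[0,1)$. The \emph{environment} is a family $p=(p_e)$ of independent variables of law $\nu$, indexed by the edges of $\Z^d$. Its expectation is denoted by $\E$.

Given $p$, the random-cluster measure on a finite subgraph $B$ with boundary condition $\xi$ is
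\[
\phi^\xi_B[\omega]\ \propto\ q^{k^\xi(\omega)}\prod_{e\in B}p_e^{\omega_e}(1-p_e)^{1-\omega_e},
\]
where $k^\xi(\omega)$ counts the clusters of $\omega$ after the identifications prescribed by $\xi$. Free and wired conditions are denoted by $0$ and $1$, and $\phi$ is the infinite-volume limit of the free measures. Set
\[
G(x)=\phi[0\lra x],\qquad G_k(x)=\E[G(x)^k].
\]
For integer $q\ge2$, $G$ is the spin correlation of the random-bond Potts model. For $q=2$ and $p_e=1-e^{-2\beta J_e}$ it is the Ising correlation $\langle\sigma_0\sigma_x\rangle$. The couplings $J_e\ge0$ may vanish and may be unbounded.

The FKG inequality for $\phi$ and the Harris inequality for $p$ give $G_k(x+y)\ge G_k(x)G_k(y)$. Hence the \emph{inverse correlation length}
\[
\tau_k(x)=\lim_{n\to\infty}-\tfrac1n\log G_k(\lfloor nx\rfloor),\qquad x\in\R^d,
\]
exists, is a seminorm with the symmetries of $\Z^d$, and satisfies $G_k(x)\le e^{-\tau_k(x)}$. By Cauchy--Schwarz, $k\mapsto\tau_k(x)$ is concave, with $\tau_0=0$. In particular $\tau_k\le k\tau_1$. The associated \emph{Wulff shape} is
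\[
\W_k=\{t\in\R^d:\ t\cdot x\le\tau_k(x)\text{ for all }x\}.
\]

Let $\La_r(y)$ be the subgraph induced by $y+\{-r,\dots,r\}^d$, let $\partial\La_r(y)$ be its set of vertices at sup-distance $r$ from $y$, and write $\La_r=\La_r(0)$. Put $\theta_r(y)=\phi^1_{\La_r(y)}[y\lra\partial\La_r(y)]$. Our assumption is the averaged form of that of \cite{CIV08}: for some $C,c>0$,
\begin{equation}\label{ED}\tag{ED}
\E[\theta_r(0)]\le Ce^{-cr}\qquad\text{for all }r\ge1.
\end{equation}
It implies that all clusters are almost surely finite and that each $\tau_k$ is a norm.

\subsection{Results}

Write $|\cdot|$ for the Euclidean norm.

\begin{Th}[The averaged two-point function]\label{thm:mean}
Assume \eqref{ED}. Then, uniformly as $|x|\to\infty$,
\[
\E\big[\phi[0\lra x]\big]=\frac{\Psi_1(x/|x|)}{|x|^{(d-1)/2}}\,e^{-\tau_1(x)}\,(1+o(1)).
\]
The functions $\Psi_1$ and $\tau_1$ are positive and analytic on $\mathbb S^{d-1}$, and $\partial\W_1$ is an analytic hypersurface of positive Gaussian curvature.
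\end{Th}

\begin{Th}[Higher moments]\label{thm:moments}
Assume \eqref{ED}, let $k\ge2$, and suppose that
\begin{equation}\label{eq:bound}
\tau_k(x)<k\,\tau_1(x)\qquad\text{for all }x\ne0.
\end{equation}
Then, uniformly as $|x|\to\infty$,
\[
\E\big[\phi[0\lra x]^k\big]=\frac{\Psi_k(x/|x|)}{|x|^{(d-1)/2}}\,e^{-\tau_k(x)}\,(1+o(1)),
\]
and $\Psi_k$, $\tau_k$, $\W_k$ have the properties listed in Theorem~\ref{thm:mean}.
\end{Th}

\begin{Th}[Binding of replicas]\label{thm:binding}
Let $d\in\{2,3\}$. If \eqref{ED} holds and $\nu$ is not a Dirac mass, then \eqref{eq:bound} holds for every $k\ge2$.
\end{Th}

Without disorder, the prefactor of the $k$-th moment is $|x|^{-k(d-1)/2}$. In dimensions two and three it therefore changes under arbitrarily weak disorder. The next statement, which follows from known tools, describes the range of our assumption.

\begin{Prop}\label{prop:range}
\begin{enumerate}
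\item[(a)] For $q=2$, \eqref{ED} holds if and only if $\tau_1\not\equiv0$.
\item[(b)] Let $q\ge1$, write $\hat p=p/(p+q(1-p))$, and let $p_c$ be the critical point of the pure model. If $\E[\hat p_e]<\hat p_c$, then \eqref{ED} holds.
\end{enumerate}
\end{Prop}

For the Ising model, Theorem~\ref{thm:mean} thus applies exactly when the averaged correlation length is finite. Condition (b) then reads $\E[\tanh\beta J_e]<\tanh\beta_c$. If bonds of unit strength are kept with probability $\rho<1$, it becomes $\rho\tanh\beta<\tanh\beta_c$, which allows $\beta>\beta_c$. This explicit region already reaches into the Griffiths phase.

\begin{Rem}
Condition \eqref{eq:bound} also holds for $d\ge4$ at strong dilution. Indeed, $\tau_k(x)\le|x|_1\log(q^k/\E[p_e^k])$, and counting paths gives $\tau_1(x)\ge-|x|_1\log(2d\,\E[p_e])$. So it suffices that $\E[p_e^k]>(2dq\,\E[p_e])^k$. For $d\ge4$, fixed $k$ and weak disorder we expect \eqref{eq:bound} to fail, and we make no claim about higher moments in that case. Nor do we address the separate question of whether \eqref{ED} holds up to the percolation threshold of the disordered model.
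\end{Rem}

\subsection{Overview of the proof}

The quantity $G_k(x)$ is the probability that $0\lra x$ in each of $k$ replicas sharing one environment. We attach to each edge touching these clusters a radius, which records how much of the environment is needed to compute its weight. If all clusters cross a hyperplane through one common edge, and no radius reaches that hyperplane, then the two sides depend on disjoint sets of couplings. The average therefore factorises exactly. Random ranges of this kind come from \cite{CFF} and were brought to OZ theory by Ott and Velenik \cite{OV}. Here they also localise the dependence on the disorder.

The main task is to show that such hyperplanes are frequent. We slice the clusters into slabs and find many levels at which all replicas pass through a bounded box. These play the role of the pre-renewal times of \cite{DM}, where slicing also replaces the skeleton calculus of \cite{CIV08}. We obtain them from a BK-type inequality for separated clusters which survives averaging. A counting argument in the style of Kesten's pattern theorem \cite{Kes} then turns boxes into single edges. Finally, we control the radii in the environment biased by the clusters.

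For Theorem~\ref{thm:binding}, we bound $G_2$ from below by testing $G$ against a multilinear function of the environment. As for directed polymers, where related functions are used in \cite{Lac}, the dimension enters through the divergence of the expected number of intersections of two directed walks.

\section{Background on the disordered random-cluster model}

Below, $c$ and $C$ are positive constants which may change from line to line. They may depend on $d,q,\nu,k$ and on parameters already fixed. For a set $F$ of edges, $p_F$ and $\omega_F$ denote restrictions. The unit vectors are $\sfe_1,\dots,\sfe_d$.

\subsection{Standard properties}

\subsubsection*{Monotonicity}
Random-cluster measures are stochastically increasing in each $p_e$ and in the boundary condition, and satisfy the domain Markov property. Conditioning on a finite set $F$ being closed amounts to setting $p_F=0$.

\subsubsection*{Finite energy}
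Opening an edge lowers the number of clusters by $0$ or $1$. Hence, for $F$ finite, $\eta\in\{0,1\}^F$ and an event $\mathcal B$ not depending on $F$,
\begin{equation}\label{eq:ratio}
\phi[\mathcal B,\ \omega_F=\eta]=q^{\vartheta|F|}\,\phi[\mathcal B\mid F\text{ closed}]\prod_{e\in F}p_e^{\eta_e}(1-p_e)^{1-\eta_e}\quad\text{for some }\vartheta\in[-1,1].
\end{equation}
The same holds in finite volume.

Let $\omega^1,\dots,\omega^k$ be \emph{replicas}, that is, conditionally independent samples of $\phi$ given $p$. Write $\PP$ and $\mathbb E$ for their averaged law and expectation. The conditional probability in \eqref{eq:ratio} does not depend on $p_F$, and $\E[p_e^i(1-p_e)^j]>0$ for all $i,j$. So for every $\eta\in(\{0,1\}^F)^k$ and every $\mathcal B$ not depending on $F$,
\begin{equation}\label{FE}\tag{FE}
\PP[\mathcal B,\ (\omega^1_F,\dots,\omega^k_F)=\eta]\ge c^{|F|}\,\PP[\mathcal B].
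\end{equation}

\subsubsection*{Dependence on one edge}
For any event $\mathcal B$, in finite or infinite volume,
\begin{equation}\label{eq:oneedge}
\phi[\mathcal B]=b_0+(b_1-b_0)\frac{u\,p_e}{u\,p_e+1-p_e},
\end{equation}
where $b_j=\phi[\mathcal B\mid\omega_e=j]$ and $u\in[1/q,1]$ do not depend on $p_e$. If $\mathcal B$ is increasing, then $b_1\ge b_0$.

\subsubsection*{Weight of a cluster}
An \emph{animal} is a finite connected subgraph $A=(V(A),E(A))$ of $\Z^d$. Let $F(A)$ be the set of edges \emph{touching} $A$, meaning with an endpoint in $V(A)$, and put
\[
v(A)=q^{1-|V(A)|}\prod_{e\in E(A)}\frac{p_e}{1-p_e}.
\]
For disjoint animals $A_1,\dots,A_m$, closing their edges gives
\begin{equation}\label{eq:cluster}
\phi[A_1,\dots,A_m\text{ are clusters}]=v(A_1)\cdots v(A_m)\,\phi\big[F(A_1)\cup\dots\cup F(A_m)\text{ closed}\big].
\end{equation}
This probability is thus \emph{non-increasing} in $p_e$ for every edge $e$ touching none of the animals.

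\subsection{The regime of exponential decay}

\begin{proof}[Proof of Proposition~\ref{prop:range}]
(a) If $\tau_1\not\equiv0$, it is a norm by symmetry. Lieb's form of Simon's inequality \cite{Lieb} gives, in every environment, $\theta_r(0)\le\sum_{y\in\partial\La_r}\phi^0_{\La_r}[0\lra y]$. The mean of the right side is at most $\sum_{y\in\partial\La_r}e^{-\tau_1(y)}$, so \eqref{ED} holds. The converse is immediate.

(b) We use a concavity argument of the kind found in \cite{OPR}. The fraction in \eqref{eq:oneedge} equals $uq\hat p_e/(1+(uq-1)\hat p_e)$, which is concave in $\hat p_e$. Applying Jensen's inequality edge by edge bounds $\E[\theta_r(0)]$ by the value of $\theta_r(0)$ in the pure model whose parameter $p_*$ satisfies $\hat p_*=\E[\hat p_e]$. Since $p_*<p_c$, this value decays exponentially in $r$ by \cite[Theorem 1.2]{DRT}.
\end{proof}

\begin{center}\bf From now on, \eqref{ED} is assumed.\end{center}

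Write $\sfC$ for the cluster of $0$ and $|\sfC|$ for its number of vertices.

\begin{Lemma}\label{lem:volume}
Let $\sfC_r$ be the cluster of $0$ in $\omega\cap\La_{\lfloor r/2\rfloor}$. There is $\lambda>0$ such that
\[
\E\,\phi\big[e^{\lambda|\sfC|}\big]<\infty\qquad\text{and}\qquad\sup_{r\ge1}\E\,\phi^1_{\La_r}\big[e^{\lambda|\sfC_r|}\big]<\infty.
\]
\end{Lemma}

\begin{proof}
Fix a large integer $r_0$; in the second case we may assume $r\ge2r_0$. Suppose that the cluster has $V>(2r_0+1)^d$ vertices. Choose in it a maximal set $Y\ni0$ with mutual sup-distances larger than $2r_0$. Then $|Y|\ge V/(4r_0+1)^d$, and $Y$ is connected by steps of sup-length at most $4r_0+1$. There are at most $(Cr_0^d)^m$ such sets of cardinality $m$.

Each $y\in Y$ is connected to $\partial\La_{r_0}(y)$, and these boxes are disjoint. By monotonicity and independence of the couplings, this has averaged probability at most $\E[\theta_{r_0}(0)]^m$ for a given $Y$. By \eqref{ED} we may choose $r_0$ with $Cr_0^d\,\E[\theta_{r_0}(0)]\le1/2$, and the volume then has an exponential tail.
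\end{proof}

The next lemma is our substitute for the BK inequality. A \emph{request} $\mathcal R$ consists of a nonempty set $I\subset\{1,\dots,k\}$ and, for each $i\in I$, a vertex $u_i$ and a set of vertices $T_i$. It is \emph{fulfilled} if $u_i\lra T_i$ in $\omega^i$ for all $i\in I$; write $\PP[\mathcal R]$ for the probability of this event. Its \emph{territory} is the union over $i\in I$ of the clusters of $u_i$ in $\omega^i$. Several requests are \emph{fulfilled apart} if all are fulfilled and no edge of $\Z^d$ touches two of their territories.

\begin{Lemma}\label{lem:BK}
For any requests $\mathcal R_1,\dots,\mathcal R_m$,
\[
\PP[\mathcal R_1,\dots,\mathcal R_m\text{ are fulfilled apart}]\le\PP[\mathcal R_1]\cdots\PP[\mathcal R_m].
\]
\end{Lemma}

\begin{proof}
Fix a realisation of the clusters involved in $\mathcal R_1,\dots,\mathcal R_{m-1}$ which fulfils these requests apart. Let $F_i$ be the set of edges touching those of the clusters that belong to replica $i$, and let $F=\bigcup_iF_i$. By \eqref{eq:cluster}, the quenched probability $\Pi(p)$ of the realisation is non-increasing in $p_{F^c}$.

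Let $(I,u_i,T_i)$ be the data of $\mathcal R_m$, and let $A\ni u_i$ be an animal with $F(A)\cap F=\emptyset$. Given $p$ and the realisation, the probability that $A$ is a cluster of $\omega^i$ equals
\begin{align*}
v(A)\,\phi[F(A)\text{ closed}\mid F_i\text{ closed}]
&\le v(A)\,\phi[F(A)\text{ closed}\mid F\text{ closed}]\\
&=\phi[A\text{ is a cluster}\mid F\text{ closed}].
\end{align*}
Summing over $A$, the conditional probability of fulfilling $\mathcal R_m$ apart from the others is at most $\Pi'(p)=\prod_{i\in I}\phi[u_i\lra T_i\mid F\text{ closed}]$. This function does not depend on $p_F$ and is non-decreasing in $p_{F^c}$. The Harris inequality, applied conditionally on $p_F$, gives
\[
\E[\Pi\,\Pi']\le\E[\Pi]\,\E[\Pi']\le\E[\Pi]\,\PP[\mathcal R_m].
\]
Sum over the realisations and conclude by induction.
\end{proof}

\section{The replicas as a renewal process}\label{sec:renewal}

In this section and the next, either $k=1$, or $k\ge2$ and \eqref{eq:bound} holds. Fix $t\in\partial\W_k$. By symmetry we may assume that $t_1=\max_j|t_j|$. The \emph{level} of a vertex $y$ is
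\[
\ell(y)=t\cdot y/t_1 .
\]
Thus $\ell(\sfe_1)=1$, and the levels of two neighbours differ by at most $1$.

We start by expanding the last factor in \eqref{eq:cluster}. For $e=\{y,y+\sfe_j\}$ put $e^-=y$, and order the edges lexicographically in $(y,j)$. For $F$ finite and $e\in F$, let $F_{<e}$ be the set of edges of $F$ preceding $e$. Define $\chi^F_e(-1)=0$, $\chi^F_e(0)=1-p_e$ and
\begin{align*}
\chi^F_e(r)&=\phi^1_{\La_r(e^-)}\big[e\text{ closed}\mid F_{<e}\cap\La_r(e^-)\text{ closed}\big]\qquad(1\le r<\infty),\\
\chi^F_e(\infty)&=\phi\big[e\text{ closed}\mid F_{<e}\text{ closed}\big].
\end{align*}

\begin{Lemma}\label{lem:radii}
The function $r\mapsto\chi_e^F(r)$ is non-decreasing, and
\[
\frac{\chi^F_e(0)}{\chi^F_e(\infty)}\ge\frac1q,\qquad\frac{\chi^F_e(r)}{\chi^F_e(\infty)}\ge1-\theta_r(e^-)\quad(r\ge1).
\]
In particular $\chi_e^F(r)\to\chi_e^F(\infty)$ almost surely.
\end{Lemma}

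\begin{proof}
Whatever the other edges, $e$ is closed with conditional probability between $1-p_e$ and $q(1-p_e)$. Together with monotonicity in the boundary condition, this gives the first two claims.

For the third, reveal the cluster of the boundary under the measure defining $\chi^F_e(r)$. It misses $e^-$ with probability at least $1-\theta_r(e^-)$. In that case either $e$ is already known to be closed, or it lies in the unexplored region. This region carries a free measure conditioned on its edges in $F_{<e}$ being closed, which is dominated by $\phi[\,\cdot\mid F_{<e}\text{ closed}]$. Either way $e$ is closed with probability at least $\chi^F_e(\infty)$.
\end{proof}

\begin{Def}
A \emph{diagram} $\Gamma$ from $y$ to $y'$ consists of animals $A_1,\dots,A_k$, each containing $y$ and $y'$, and of an integer \emph{radius} $r_{i,e}\ge0$ for each $i$ and each $e\in F(A_i)$. Its \emph{body} is $U(\Gamma)=\bigcup_iV(A_i)$, its \emph{boxes} are the $\La_{r_{i,e}}(e^-)$ with $r_{i,e}\ge1$, and its weight is
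\[
\sfw(\Gamma)=\prod_{i=1}^k\Big(v(A_i)\prod_{e\in F(A_i)}\big(\chi_e^{F(A_i)}(r_{i,e})-\chi_e^{F(A_i)}(r_{i,e}-1)\big)\Big)\ \ge0.
\]
A vertex $z$ is a \emph{neck} if $\ell(y)\le\ell(z)\le\ell(y')-1$ and the vertices of the body with level in $[\ell(z),\ell(z)+1]$ are exactly $z$ and $z+\sfe_1$. If, in addition, no vertex of a box has its level in this interval, the edge $\{z,z+\sfe_1\}$ is a \emph{junction}. A diagram without junctions is \emph{irreducible}.
\end{Def}

By \eqref{eq:cluster} and Lemma~\ref{lem:radii}, the sum of $\sfw(\Gamma)$ over the radii is $\prod_i\phi[A_i\text{ is a cluster}]$. Therefore, almost surely,
\begin{equation}\label{eq:expansion}
G(x)^k=\sum_{\Gamma:\,0\to x}\sfw(\Gamma).
\end{equation}

A diagram from $y$ to $y'$ is \emph{left-pointed} if all vertices of $U(\Gamma)\setminus\{y\}$ and of the boxes have level larger than $\ell(y)$. It is \emph{right-pointed} if all vertices of $U(\Gamma)\setminus\{y'\}$ and of the boxes have level smaller than $\ell(y')$. Put $b=\{y-\sfe_1,y\}$ and $b'=\{y',y'+\sfe_1\}$. The weight of a left-pointed diagram depends on $p_b$ only through a factor $(1-p_b)^k$, and likewise for $b'$ and right-pointed diagrams. For right-pointed, left-pointed and doubly pointed diagrams respectively, set
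\[
\sfw_{\rm first}=\Big(\frac{p_{b'}}{q(1-p_{b'})}\Big)^k\sfw,\qquad
\sfw_{\rm last}=\frac{\sfw}{(1-p_b)^k},\qquad
\sfw_{\rm mid}=\frac{\sfw_{\rm first}}{(1-p_b)^k}.
\]
The means of these weights are constant multiples of $\E[\sfw]$. Each weight depends only on the couplings in its \emph{support}: the edges touching the body or lying in a box, with $b$ excluded in the last two cases.

A \emph{link} is an irreducible doubly pointed diagram. The \emph{step} of a right-pointed diagram is $y'+\sfe_1-y$. The step of a link has level at least $1$.

\begin{Lemma}\label{lem:factor}
Cutting at the junctions is a bijection between diagrams with $N+1\ge1$ junctions and sequences $\Gamma_0,\dots,\Gamma_{N+1}$ of irreducible diagrams in which $\Gamma_0$ is right-pointed, $\Gamma_1,\dots,\Gamma_N$ are links, $\Gamma_{N+1}$ is left-pointed, and each starts at the end of the previous one shifted by $\sfe_1$. Moreover
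\[
\sfw(\Gamma)=\sfw_{\rm first}(\Gamma_0)\,\sfw_{\rm mid}(\Gamma_1)\cdots\sfw_{\rm mid}(\Gamma_N)\,\sfw_{\rm last}(\Gamma_{N+1}),
\]
and the factors have disjoint supports.
\end{Lemma}

\begin{proof}
Let $b=\{z,z+\sfe_1\}$ be a junction. The body consists of a lower part, of levels at most $\ell(z)$, and an upper part, of levels at least $\ell(z)+1$. An edge touching both has its endpoints at exactly these two levels, so it is $b$. Every $A_i$ therefore contains $b$, and removing $b$ splits it into two animals.

A box is connected, avoids the levels in $[\ell(z),\ell(z)+1]$ and contains the edge to which it is attached. It thus lies strictly on the side of that edge, and $b$ has radius $0$. So $\Gamma$ splits into a right-pointed diagram $\Gamma'$ and a left-pointed diagram $\Gamma''$. Conversely, two such diagrams can be glued along $b$, and the junctions of the result are $b$ and those of the two parts.

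No edge in a box of one part touches the body of the other or lies in one of its boxes. Hence gluing leaves the factors $\chi$ unchanged, and $p_b$ is the only coupling on which both weights depend. In each replica, gluing multiplies the product of the two factors $v$ by $p_b/(q(1-p_b))$, and the factor $\chi_b(0)=1-p_b$ is counted once instead of twice. This gives $\sfw(\Gamma)=\sfw_{\rm first}(\Gamma')\,\sfw_{\rm last}(\Gamma'')$. Iterate.
\end{proof}

Let $I(x)$ be the sum of $\E[\sfw]$ over irreducible diagrams from $0$ to $x$. Let $f(x)$ be the sum of $\E[\sfw_{\rm mid}]$ over links starting at $0$ with step $x$. Define $f_{\rm first}(x)$ in the same way from irreducible right-pointed diagrams with step $x$, and $f_{\rm last}(x)$ from irreducible left-pointed diagrams from $0$ to $x$. The goal of this section is the following statement.

\begin{Th}[Renewal structure with a mass gap]\label{thm:renewal}
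We have
\begin{equation}\label{eq:renewal}
G_k=I+f_{\rm first}*\Big(\sum_{N\ge0}f^{*N}\Big)*f_{\rm last}.
\end{equation}
Moreover, there is $\eps>0$ such that
\begin{equation}\label{eq:gap}
\sum_x\ \sum_{\substack{\Gamma:\,0\to x\\ \text{irreducible}}}e^{t\cdot x+\eps|U(\Gamma)|}\,\E[\sfw(\Gamma)]<\infty.
\end{equation}
\end{Th}

In the next three subsections, $x$ is a vertex whose level $n=\ell(x)$ is large. Recall that $G_k(x)\le e^{-t\cdot x}=e^{-t_1n}$. An event is \emph{negligible} if its $\PP$-probability is at most $Ce^{-t_1n-cn}$, uniformly in $x$.

Let $\sfC^i$ be the cluster of $0$ in $\omega^i$, and let $U$ be the union of the vertex sets of these clusters. By Lemma~\ref{lem:volume} and H\"older's inequality, $|U|$ has an exponential moment. Fix $K$ such that $\{|U|>Kn\}$ is negligible, and put
\[
\mathcal E=\{0\lra x\text{ in every replica},\ |U|\le Kn\}.
\]

\subsection{Density of bottlenecks}

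Let $\mathcal H=30\Z\cap[30,n-30]$ and $U_h=\{y\in U:|\ell(y)-h|\le10\}$. Call $h\in\mathcal H$ a \emph{$D$-bottleneck} if $U_h$ has sup-diameter at most $D$.

\begin{Prop}\label{prop:bottle}
There are $D,c_1>0$ such that the event that $\mathcal E$ occurs with fewer than $c_1n$ $D$-bottlenecks is negligible.
\end{Prop}

\begin{proof}
Let $L$ be a large multiple of $60$. Constants in this proof do not depend on $L$.

\smallskip\noindent\textbf{Slicing.}
For $o\in\{30,60,\dots,L\}$, consider the \emph{walls} $\{y:|\ell(y)-o-jL|<1\}$, $j\in\Z$. Walls with different $o$ are disjoint. On $\mathcal E$ we can therefore choose $o$ so that the set $X$ of vertices of $U$ lying in the walls satisfies $|X|\le30Kn/L$.

Put $N=\lfloor n/L\rfloor-2$. For $0\le j<N$, the $j$-th \emph{slab} is the region between the walls $j$ and $j+1$. Its middle level $h_j=o+jL+L/2$ belongs to $\mathcal H$. By a \emph{component} we mean a connected component of the subgraph of $\Z^d$ induced by $U\setminus X$. Since a path cannot jump over a wall, a component which meets a slab is contained in it.

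Say that slab $j$ is \emph{split} if $U_{h_j}$ meets at least two components. If it is not split and contains at most $8KL$ vertices of $U$, then $h_j$ is an $8KL$-bottleneck. At most $n/(8L)\le N/4$ slabs contain more vertices. So it suffices to show that, for some $L$, the event $\mathcal E'$ that $\mathcal E$ occurs with at least $N/2$ split slabs is negligible.

\smallskip\noindent\textbf{Requests.}
Let $\tilde\omega^i$ be obtained from $\omega^i$ by closing all edges touching $X$. The $\tilde\omega^i$-cluster of a vertex of $\sfC^i\setminus X$ lies in a single component. A path from $0$ to $x$ in $\omega^i$ crosses each slab. Hence slab $j$ contains a neighbour $u_{ij}\in\sfC^i$ of $X$ which is connected in $\tilde\omega^i$ to
\[
T_{ij}=\{y:\ell(y)\ge\ell(u_{ij})+L-4\}.
\]
Partition the replicas according to the component containing $u_{ij}$. Each class defines a request, with data $u_{ij}$ and $T_{ij}$.

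If slab $j$ is split but there is only one class, we add a request. Take a vertex of $U_{h_j}$ in another component, and $i$ such that $\sfC^i$ contains it. Its $\tilde\omega^i$-cluster contains a neighbour $u$ of $X$, because $\sfC^i$ is connected and leaves the slab. The added request asks that $u$ be connected, in replica $i$, to $\{y:|\ell(y)-\ell(u)|\ge L/2-12\}$.

Different requests have their territories in different components, so they are fulfilled apart in $\tilde\omega$. Every split slab carries at least two requests.

\smallskip\noindent\textbf{Cost of a slab.}
If $k\ge2$, then \eqref{eq:bound}, compactness and the concavity of $m\mapsto\tau_m$ give $\alpha>0$ such that $\tau_m\ge(m/k+\alpha)\tau_k$ for $1\le m<k$. Put $\alpha_m=m/k+\alpha$ for such $m$, and $\alpha_k=1$. Note that $\ell(y)\ge L-4$ implies $\tau_k(y)\ge t_1(L-4)$. By the inequalities of H\"older and Minkowski and by translation invariance, the request of a class of $m$ replicas has probability at most
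\[
\Big(\sum_{y:\,\ell(y)\ge L-4}G_m(y)^{1/m}\Big)^m
\le\Big(\sum_{y:\,\tau_k(y)\ge t_1(L-4)}e^{-\alpha_m\tau_k(y)/m}\Big)^m
\le CL^{dk}e^{-\alpha_mt_1L}.
\]
An added request has probability at most $Ce^{-cL}$ by Lemma~\ref{lem:volume}. So the product of the probabilities of the requests of a slab is at most $L^Ce^{-t_1L}$, and at most $L^Ce^{-t_1L-cL}$ if there are at least two of them.

\smallskip\noindent\textbf{Entropy.}
Order $X$ along a depth-first traversal, started at $0$, of a spanning tree of $U$. The increments of the resulting sequence have total $\ell^1$-length at most $2Kn$. The number of possible sets $X$ is therefore at most
\[
\sum_{m\le30Kn/L}e^{2Kn/L}\Big(\sum_{y\in\Z^d}e^{-|y|_1/L}\Big)^m\le L^{Cn/L}.
\]
Given $o$ and $X$, the requests are specified by $k+1$ subsets of the set of neighbours of $X$ and a bounded number of choices per slab. This leaves $e^{Cn/L}$ possibilities.

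Fix $o$, $X$ and the requests. The event that they are fulfilled apart in $\tilde\omega$ does not depend on the edges touching $X$. By \eqref{FE} and Lemma~\ref{lem:BK}, its probability is at most $C^{|X|}$ times the product of the probabilities of the requests. Altogether,
\[
\PP[\mathcal E']\le L^{Cn/L}\,e^{-t_1LN-cLN/2}.
\]
Since $LN\ge n-3L$, this is negligible once $L$ is fixed large enough.
\end{proof}

\subsection{From bottlenecks to necks}

Necks depend only on the animals. Call $h\in\mathcal H$ \emph{marked} if there is a neck with level in $[h-1,h)$.

\begin{Prop}\label{prop:necks}
There is $\delta>0$ such that the event that $\mathcal E$ occurs with at most $\delta n$ marked levels is negligible.
\end{Prop}

\begin{proof}
Put $m=\lceil c_1n\rceil$ and $j=\lfloor\delta n\rfloor$, with $\delta<c_1$. Let $\mathcal A$ be the set of $k$-tuples of animals containing $0$ and $x$ which have at least $m$ $D$-bottlenecks and at most $j$ marked levels. Identify a tuple $\mathbf A$ with the event $\{\sfC^i=A_i\text{ for all }i\}$. By Proposition~\ref{prop:bottle}, it suffices to show that $\mathcal A$ is negligible.

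We describe a surgery at a bottleneck $h$. Let $y^*$ be the lexicographically first vertex of $U_h$, and set
\[
Q=\{y:|y_a-y^*_a|\le D\text{ for }2\le a\le d\},\qquad
Q^\pm=\{y\in Q:3\le\pm(\ell(y)-h)\le9\}.
\]
Each of $Q^+$ and $Q^-$ induces a connected subgraph, since it meets every line of $Q$ parallel to $\sfe_1$ in a segment, and segments on neighbouring lines are adjacent. In every $A_i$, delete the vertices with $|\ell-h|<3$. Then add the subgraphs induced by $Q^\pm$, and the segment of the line $y^*+\Z\sfe_1$ joining them.

Every connected part left by the deletion contains a neighbour of a deleted vertex. That neighbour lies in $U_h\subset Q$, and so in $Q^-\cup Q^+$. The new graph is therefore an animal containing $0$ and $x$. The level $h$ is now marked by a unique neck, and all changes lie within a bounded distance of this neck. Surgeries at different levels of $\mathcal H$ do not interfere, and they do not affect the marking of other levels.

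Given $\mathbf A\in\mathcal A$, operate at any $j$ of its first $m$ bottlenecks to obtain $\mathbf A'$. The events $\mathbf A$ and $\mathbf A'$ prescribe the same states outside a set of $Cj$ edges, so $\PP[\mathbf A]\le C^j\PP[\mathbf A']$ by \eqref{FE}. The tuple $\mathbf A'$ has at most $2j$ marked levels. Given $\mathbf A'$, there are thus at most $4^j$ choices for the operated levels, and then at most $C^j$ choices for $\mathbf A$. It follows that
\[
\binom mj\,\PP[\mathcal A]\le C^j\,G_k(x)\le C^je^{-t_1n},
\]
with $C$ independent of $\delta$. As $\binom mj\ge(c_1/\delta)^j$, a small $\delta$ gives $\PP[\mathcal A]\le2^{-j}e^{-t_1n}$.
\end{proof}

\subsection{From necks to junctions}

Fix a tuple $\mathbf A$ of animals containing $0$ and $x$, with $|U|\le Kn$ and more than $\delta n$ marked levels. Define a probability measure $\QQ$ as follows. The environment has density proportional to $\prod_i\phi[\sfC=A_i]$. Given the environment, the radii $R_{i,e}$ are independent, with
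\[
\QQ[R_{i,e}\le r\mid p]=\chi_e^{F(A_i)}(r)\big/\chi_e^{F(A_i)}(\infty).
\]
A diagram $\Gamma$ with animals $\mathbf A$ then has $\QQ$-probability $\E[\sfw(\Gamma)]/\PP[\mathbf A]$.

\begin{Prop}\label{prop:junction}
Uniformly in $\mathbf A$ as above, $\QQ[\text{there is no junction}]\le Ce^{-cn}$.
\end{Prop}

The couplings along the animals are biased under $\QQ$, so \eqref{ED} does not apply directly. The following lemma deals with this. Put $F=\bigcup_iF(A_i)$.

\begin{Lemma}\label{lem:biased}
For every $K_0$ there is $c_2>0$, independent of $\mathbf A$, with the following property. Let $B_j=\La_{r_j-1}(y_j)$, $1\le j\le N$, be disjoint boxes with $r_j\ge4$, and let $S=\sum_jr_j$. If their union $B$ contains at most $K_0S$ edges of $F$, then
\[
\QQ\Big[\prod_{j=1}^N\theta_{r_j-1}(y_j)\Big]\le2e^{-c_2S}.
\]
\end{Lemma}

\begin{proof}
We use two properties of the environment under $\QQ$.
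\begin{enumerate}
\item[(i)] By \eqref{eq:cluster}, its density is non-increasing in $p_{F^c}$.
\item[(ii)] By \eqref{eq:ratio}, for any finite set $F'$ of edges, the conditional law of $p_{F'}$ given the other couplings has density at most $C^{|F'|}$ with respect to $\nu^{\otimes F'}$.
\end{enumerate}
Given $p$, sample a configuration $\eta$ on $B$ from $\bigotimes_j\phi^1_{B_j}$. We must bound the probability of the event $\mathcal C$ that $y_j\lra\partial B_j$ in $\eta$ for every $j$. Put $m_j=\lfloor(r_j-1)/2\rfloor\ge r_j/4$, and let $V$ be the sum over $j$ of the size of the cluster of $y_j$ in $\eta\cap\La_{m_j}(y_j)$.

\smallskip\noindent\textbf{Large volume.}
The function $\Phi(p)=\QQ[e^{\lambda V}\mid p]$ depends only on $p_B$ and is non-decreasing. By (i) and the Harris inequality in the variables $p_{B\setminus F}$, then by (ii), and finally by Lemma~\ref{lem:volume},
\[
\QQ[\Phi]\le\QQ\big[\E[\Phi\mid p_{B\cap F}]\big]\le C^{K_0S}\,\E[\Phi]\le C^{K_0S+N}.
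\]
Hence $\QQ[V\ge K_2S]\le e^{-S}$ for some $K_2$ depending on $K_0$.

\smallskip\noindent\textbf{Small volume.}
Condition on $p$ and $\eta$ off an edge $e$. By (ii) and \eqref{eq:ratio}, the law of $p_e$ has a bounded density with respect to $\nu$. Since $\nu$ is carried by $[0,1)$, the conditional mean of $1-p_e$ is at least some $c>0$. So $e$ is closed with probability at least $c$, whatever the rest of $\eta$.

Reveal $\eta$ one box after the other. In $B_j$, reveal $\La_m(y_j)$ for $m=0,1,\dots,m_j$ in turn. At stage $m<m_j$, call \emph{active} the vertices of $\partial\La_m(y_j)$ connected to $y_j$ inside $\La_m(y_j)$, and call the stage \emph{thin} if there are at most $8K_2$ of them. At a thin stage, all unrevealed edges at the active vertices are closed with conditional probability at least $c'=c^{16dK_2}$, and this prevents $\mathcal C$.

There are at least $S/4$ stages, and at most $V$ active vertices in total. If $V<K_2S$, at least $S/8$ stages are thin. Hence $\QQ[\mathcal C,\ V<K_2S]\le(1-c')^{S/8}$.
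\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:junction}]
Keep one neck for each marked level, so that the levels of the necks are at least $29$ apart. Let $\mathcal P$ be the set of pairs $(i,e)$ with $e\in F(A_i)$, and call $\ell(e^-)$ the level of the pair. We have $|\mathcal P|\le2dkKn$. We use twice Vitali's lemma: a finite family of intervals has a disjoint subfamily whose threefold dilations cover the whole family.

\smallskip\noindent\textbf{Regular necks.}
A neck $z$ is \emph{regular} if, for every $r\ge1$, at most $K_1r$ pairs have their level in $[\ell(z)-r,\ell(z)+r]$. For each other neck choose an interval violating this condition, and apply Vitali's lemma. The selected half-lengths $r$ add up to at most $|\mathcal P|/K_1$, and each dilated interval contains the levels of at most $2r$ necks. For $K_1$ large there are therefore at least $\delta n/2$ regular necks.

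Say that $(i,e)$ \emph{covers} the neck $z$ if $R_{i,e}\ge1$ and $|\ell(e^-)-\ell(z)|\le2dR_{i,e}$. Levels in $\La_r(e^-)$ differ from $\ell(e^-)$ by at most $dr$. So a neck covered by no pair yields a junction. Call a pair \emph{large} if $R_{i,e}>r_0$, where $r_0\ge4$ is chosen below.

\smallskip\noindent\textbf{Large radii.}
Let $\mathcal L$ be the event that at least $\delta n/4$ regular necks are covered by large pairs. On $\mathcal L$, apply Vitali's lemma to the intervals of centre $\ell(e^-)$ and half-length $2dR_{i,e}$ of the large pairs which cover a regular neck. We obtain pairs $(i_j,e_j)$ with radii $r_j>r_0$ and disjoint intervals, each containing the level of a regular neck. The $j$-th dilated interval contains the levels of at most $dr_j$ necks, so $S=\sum_jr_j\ge\delta n/(4d)$.

Fix a family of pairs and radii with these properties. The boxes $\La_{r_j-1}(e_j^-)$ are disjoint. By regularity, the $j$-th box contains at most $3dK_1r_j$ edges of $F$. Lemmas~\ref{lem:radii} and~\ref{lem:biased}, with $K_0=3dK_1$, show that
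\[
\QQ[R_{i_j,e_j}=r_j\text{ for all }j]\le2e^{-c_2S},
\]
where $c_2$ does not depend on $r_0$. Summing over the families,
\[
\QQ[\mathcal L]\le2e^{-c_2\delta n/(8d)}\Big(1+\sum_{r>r_0}e^{-c_2r/2}\Big)^{|\mathcal P|}\le2e^{-cn}
\]
once $r_0$ is fixed large enough.

\smallskip\noindent\textbf{Small radii.}
Condition on $p$, on the set of large pairs and on their radii, and suppose that $\mathcal L$ fails. The remaining radii are independent, and each vanishes with probability at least $1/q$ by Lemma~\ref{lem:radii}. Among the regular necks not covered by large pairs, select $cn$ whose levels are more than $4dr_0$ apart.

A selected neck can only be covered by the pairs which are not large and have level within $2dr_0$ of its own. There are at most $2dK_1r_0$ of these, and they form disjoint sets for different selected necks. Thus each selected neck yields a junction with probability at least $q^{-2dK_1r_0}$, independently of the others. The claim follows.
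\end{proof}

\subsection{Proof of Theorem~\ref{thm:renewal}}

Average \eqref{eq:expansion}. The factors in Lemma~\ref{lem:factor} are independent, and the construction is translation invariant. This gives \eqref{eq:renewal}.

Next we claim that
\begin{equation}\label{eq:I}
I(x)\le Ce^{-t\cdot x-c|x|}.
\end{equation}
If $t\cdot x\le\tau_k(x)/2$, this follows from $I(x)\le G_k(x)\le e^{-\tau_k(x)}$. Otherwise $n=\ell(x)\ge c|x|$. By Proposition~\ref{prop:necks}, the tuples with $|U|>Kn$ or with at most $\delta n$ marked levels form a negligible event. By Proposition~\ref{prop:junction}, the other tuples contribute at most $Ce^{-cn}G_k(x)$ to $I(x)$. This proves \eqref{eq:I}.

Finally, choose $K'$ so large that
\[
\sum_xe^{t\cdot x}\,\mathbb E\big[e^{\lambda|U|/(2k)};\ |U|>K'|x|\big]<\infty.
\]
For $\eps\le\lambda/(2k)$, this bounds the part of \eqref{eq:gap} where $|U(\Gamma)|>K'|x|$. The rest is at most $\sum_xe^{t\cdot x+\eps K'|x|}I(x)$, which is finite for small $\eps$ by \eqref{eq:I}. \qed

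\section{Local limit theorem for the renewal process}\label{sec:llt}

From here on, the derivation of the asymptotics follows the classical route of \cite{CI}.

\subsection{Strict convexity of the Wulff shape}

For a function $g$ on $\Z^d$, write $\hat g(s)=\sum_xg(x)e^{s\cdot x}$. A diagram from $0$ to $x$ has $|U(\Gamma)|\ge|x|$. By \eqref{eq:gap}, the functions $\hat I$, $\hat f$, $\hat f_{\rm first}$ and $\hat f_{\rm last}$ are therefore finite and analytic in a neighbourhood $\mathcal N$ of $t$.

\begin{Lemma}\label{lem:aperiodic}
The differences of points in the support of $f$ generate $\Z^d$.
\end{Lemma}

\begin{proof}
Let $M$ be large, and let $y$ be $M\sfe_1$ or one of the points $M\sfe_1+\sfe_j$. Let $A$ be the subgraph induced by $0$, $y$ and the vertices $z$ with $0<\ell(z)<\ell(y)$ and $|z_a|\le1$ for $a\ge2$. It is connected. A closed unit interval in $[0,\ell(y)]$ contains a half-open unit interval in $(0,\ell(y))$, and so contains the level of a vertex of $A$ on each of its $3^{d-1}$ lines parallel to $\sfe_1$. Hence there is no neck. Taking all animals equal to $A$ and all radii equal to $0$ gives a link of positive mean weight and step $y+\sfe_1$.
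\end{proof}

The same diagrams show that $\hat f_{\rm first}$ and $\hat f_{\rm last}$ are positive. By \eqref{eq:renewal}, for $s\in\mathcal N$ we have $\hat G_k(s)<\infty$ if and only if $\hat f(s)<1$. On the other hand, $\hat G_k$ is finite in the interior of $\W_k$ and infinite outside $\W_k$. Since steps have positive level, $t\cdot\nabla\hat f>0$. It follows that
\[
\partial\W_k\cap\mathcal N=\{s\in\mathcal N:\hat f(s)=1\},
\]
and that this set is an analytic hypersurface. The Hessian of $\hat f$ is positive definite by Lemma~\ref{lem:aperiodic}, so the curvature is positive.

As $t$ was arbitrary, the Gauss map of $\partial\W_k$ is an analytic diffeomorphism onto $\mathbb S^{d-1}$. Write $v\mapsto s(v)$ for its inverse. Then $\tau_k(v)=s(v)\cdot v$ is analytic.

\subsection{The renewal function and proof of Theorems~\ref{thm:mean} and~\ref{thm:moments}}

For $s\in\partial\W_k\cap\mathcal N$, the function $P_s(y)=f(y)e^{s\cdot y}$ is a probability distribution with exponential tails. Its mean $\mu_s=\nabla\hat f(s)$ is an outer normal to $\W_k$ at $s$, and its covariance matrix $\Sigma_s$ is invertible. Let
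\[
H_s=\sum_{N\ge0}P_s^{*N}.
\]
Levels increase at each step, so $H_s\le1$.

\begin{Lemma}\label{lem:green}
Let $y=T\mu_s+\zeta\in\Z^d$, with $\zeta\perp\mu_s$ and $|\zeta|\le2\sqrt T$. As $T\to\infty$, uniformly in $\zeta$ and in $s$ near $t$,
\[
H_s(y)=\gamma_s\,T^{-(d-1)/2}\,e^{-\mathcal Q_s(\zeta)/(2T)}\,(1+o(1)),
\]
where $\gamma_s^{-2}=(2\pi)^{d-1}(\det\Sigma_s)\,\mu_s\cdot\Sigma_s^{-1}\mu_s$ and $\mathcal Q_s(\zeta)=\min_{a\in\R}(\zeta-a\mu_s)\cdot\Sigma_s^{-1}(\zeta-a\mu_s)$.
\end{Lemma}

\begin{proof}
By Chernoff's bound, the terms with $|N-T|>T^{3/5}$ contribute $O(e^{-cT^{1/5}})$. For the others we use the local central limit theorem \cite[\S22]{BR}, which applies by Lemma~\ref{lem:aperiodic}:
\[
P_s^{*N}(y)=\frac{\exp\big(-(y-N\mu_s)\cdot\Sigma_s^{-1}(y-N\mu_s)/(2N)\big)}{(2\pi N)^{d/2}(\det\Sigma_s)^{1/2}}+O(N^{-(d+1)/2}).
\]
The error is uniform in $y$. It is also locally uniform in $s$, because the laws $P_s$ have a common support, vary continuously and have uniform exponential moments. The errors add up to $o(T^{-(d-1)/2})$. In the main term, replacing $N$ by $T$ in the two denominators costs a factor $1+o(1)$. What remains is a Riemann sum, in the variable $(N-T)/\sqrt T$, for a Gaussian integral whose value is the one stated.
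\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:mean} and~\ref{thm:moments}]
By compactness, it suffices to treat directions $v=x/|x|$ for which $s=s(v)$ is close to a given $t$. Then $s\cdot x=\tau_k(x)$ and $x=T\mu_s$ with $T=|x|/|\mu_s|$. By \eqref{eq:renewal} and \eqref{eq:I},
\[
e^{\tau_k(x)}G_k(x)=O(e^{-c|x|})+\sum_w(f_{\rm first}*f_{\rm last})(w)\,e^{s\cdot w}\,H_s(x-w).
\]
Since $H_s\le1$, the terms with $|w|>\log^2|x|$ contribute less than any negative power of $|x|$. Lemma~\ref{lem:green} applies to the others. This yields the asymptotic formula, with
\[
\Psi_k(v)=\hat f_{\rm first}(s)\,\hat f_{\rm last}(s)\,\gamma_s\,|\mu_s|^{(d-1)/2},
\]
which is positive and analytic in $v$. The statements on $\tau_k$ and $\W_k$ were proved above.
\end{proof}

\section{Binding of replicas in dimensions two and three}

Assume that $\nu$ is not a Dirac mass. We apply Sections~\ref{sec:renewal} and~\ref{sec:llt} with $k=1$ and a fixed $t\in\partial\W_1$, normalised as before. Write $H=H_t$ and $\mu=\mu_t$. For a link $\Gamma$ with step $X(\Gamma)$, put
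\[
\mathsf m(\Gamma)=e^{t\cdot X(\Gamma)}\,\sfw_{\rm mid}(\Gamma).
\]
For $y\in\Z^d$, let $b_y=\{y,y+\sfe_1\}$, and let $g_y$ be $p_{b_y}$ centred and normalised to have variance one. The $g_y$ are bounded and independent.

In a left- or right-pointed diagram every radius is at most $|U(\Gamma)|$, because $\La_r(e^-)$ contains vertices of levels $\ell(e^-)\pm r$. The support of such a diagram therefore lies within distance $C|U(\Gamma)|$ of its starting point.

\subsection{The response of a link}

Define
\[
\mathfrak a=\sum_{\Gamma}\sum_{y\in\Z^d}\E[\mathsf m(\Gamma)\,g_y],
\]
where the first sum is over links starting at $0$. A term vanishes unless $b_y$ is in the support of $\Gamma$. By \eqref{eq:gap}, the sum $\mathfrak A$ of the absolute values of the terms is finite. Individual terms may be negative.

\begin{Lemma}\label{lem:response}
We have $\mathfrak a>0$.
\end{Lemma}

\begin{proof}
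Apply \eqref{eq:oneedge} to $\{0\lra x\}$ and $e=b_y$. The fraction there has derivative at least $1/q$ in $p_e$. By monotonicity, its coefficient is at least $\phi[e\text{ pivotal}\mid\omega_e=1]$. A junction is open and pivotal. Integrating first over $p_e$, we obtain
\begin{equation}\label{eq:russo}
\sum_{\Gamma:\,0\to x}\E[\sfw(\Gamma)g_y]=\E[G(x)g_y]\ \ge\ c\sum_{\Gamma:\,0\to x}\E[\sfw(\Gamma)]\,\mathbf 1\{b_y\text{ is a junction of }\Gamma\}.
\end{equation}

Let $s=\vartheta t$ with $\vartheta\uparrow1$. Multiply \eqref{eq:russo} by $e^{s\cdot x}$, and sum over $x$ and over $|y|\le K'|x|$, with $K'$ large. Irreducible diagrams contribute $O(1)$, by \eqref{eq:I}. Any other diagram is made of pointed pieces, so it only involves edges within distance $C|U(\Gamma)|$ of $0$. For these diagrams, dropping the restriction on $y$ changes each side by at most
\[
C\sum_xe^{s\cdot x}\,\mathbb E\big[|U|^d;\ C|U|\ge K'|x|\big]=O(1),
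\]
by Lemma~\ref{lem:volume}.

Now use Lemma~\ref{lem:factor}. On the left, $b_y$ must lie in the support of exactly one piece, and the first and last pieces contribute $O(1/(1-\hat f(s)))$. On the right, a diagram with $N$ links between these two pieces has $N+1$ junctions. We get
\[
\frac{\hat f_{\rm first}(s)\hat f_{\rm last}(s)}{(1-\hat f(s))^2}\,(\mathfrak a+o(1))+O\Big(\frac1{1-\hat f(s)}\Big)\ \ge\ c\,\frac{\hat f_{\rm first}(s)\hat f_{\rm last}(s)}{(1-\hat f(s))^2}.
\]
Since $\hat f(s)\uparrow1$, this gives $\mathfrak a\ge c$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:binding}}

It suffices to show that $2t\notin\W_2$. Indeed, $t$ is arbitrary, so the compact set $\W_2\subset2\W_1$ then lies in the interior of $2\W_1$. This means that $\tau_2<2\tau_1$ off the origin, and concavity gives $\tau_k\le\frac k2\tau_2<k\tau_1$.

Suppose to the contrary that $2t\in\W_2$. Writing $\|\cdot\|_2$ for the $L^2$ norm over the environment, we then have
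\begin{equation}\label{eq:L2}
\|e^{t\cdot x}G(x)\|_2\le1\qquad\text{for all }x.
\end{equation}

\smallskip\noindent\textbf{The kernel.}
For $M$ large, let $\mathcal D$ be the set of lattice points $T\mu+\zeta$ with $\zeta\perp\mu$, $M\le T\le M^2$ and $|\zeta|\le\sqrt T$. Its points have level at least $cM$. By Lemma~\ref{lem:green},
\[
\Xi:=\sum_{y\in\mathcal D}H(y)^2\ \ge\ c\int_M^{M^2}T^{-(d-1)/2}\,dT\ \xrightarrow[M\to\infty]{}\ \infty .
\]
This is the only place where $d\le3$ is used. Put $\psi=H\mathbf 1_{\mathcal D}/\Xi$, so that $\sum\psi H=1$ and $\sum\psi^2=1/\Xi$.

Call a link \emph{short} if its body has at most $\log^2M$ vertices. The support and the step of a short link starting at $0$ lie within distance $\rho=C\log^2M$ of $0$. Let $H'$ be defined as $H$, using short links only. A chain of links with total step $y$ has at most $\ell(y)$ links, so \eqref{eq:gap} gives $0\le H(y)-H'(y)\le C|y|e^{-\eps\log^2M}$. Together with Lemma~\ref{lem:green}, this shows that $H'(y-w)/H(y)\to1$, uniformly in $y\in\mathcal D$ and $|w|\le2\rho$. Hence
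\begin{equation}\label{eq:J}
J(w):=\sum_y\psi(y)H'(y-w)\ \xrightarrow[M\to\infty]{}\ 1\qquad\text{uniformly in }|w|\le2\rho.
\end{equation}

\smallskip\noindent\textbf{Upper bound.}
For $x\ne0$, let $Z(x)$ be the sum of $\prod_j\mathsf m(\Gamma_j)$ over chains of short links starting at $0$ with total step $x$. Complete each chain by the one-vertex diagram at $x$ with zero radii. By Lemma~\ref{lem:factor},
\[
Z(x)\prod_{e\in F_x}(1-p_e)\le e^{t\cdot x}G(x),
\]
where $F_x$ consists of $\{-\sfe_1,0\}$ and the edges at $x$ other than $\{x-\sfe_1,x\}$. Since $Z(x)$ does not depend on $p_{F_x}$, \eqref{eq:L2} gives $\|Z(x)\|_2\le C$.

For $N\ge1$, define
\[
Y_N(x)=\sum_{y_1,\dots,y_N}\psi(y_1)\,\psi(y_2-y_1)\cdots\psi(x-y_N)\,g_{y_1}\cdots g_{y_N}.
\]
The levels of $y_1,\dots,y_N$ are increasing, so the products $g_{y_1}\cdots g_{y_N}$ are orthonormal. Thus $\sum_x\|Y_N(x)\|_2^2=\Xi^{-N-1}$. At most $(CNM^2)^d$ points $x$ contribute. By Cauchy--Schwarz,
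\begin{equation}\label{eq:upper}
\Theta_N:=\sum_x\E[Z(x)Y_N(x)]\le C\,(CNM^2)^{d/2}\,\Xi^{-(N+1)/2}.
\end{equation}

\smallskip\noindent\textbf{Lower bound.}
Expand $\Theta_N$ over chains and over $y_1,\dots,y_N$. A term vanishes unless each $b_{y_j}$ lies in the support of a link of the chain. The levels of the $y_j$ are at least $cM$ apart, which is much more than $\rho$. So these links are distinct and occur in the order of the indices. The supports are disjoint, and the expectation factorises over the links.

Let $\kappa(w,w')$ be the sum of $\E[\mathsf m(\Gamma)g_w]$ over short links starting at $0$ with step $w+w'$. Suppose that the link containing $b_{y_j}$ starts at $y_j-w_j$ and has step $w_j+w_j'$. The links between it and the one containing $b_{y_{j+1}}$ then contribute $H'(y_{j+1}-y_j-w'_j-w_{j+1})$. Summing over the increments of $0,y_1,\dots,y_N,x$ gives
\[
\Theta_N=\sum J(w_1)\,\kappa(w_1,w_1')\,J(w_1'+w_2)\,\kappa(w_2,w_2')\cdots\kappa(w_N,w_N')\,J(w_N'),
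\]
where all variables have norm at most $\rho$. In other words $\Theta_N=\Phi_N(0)$, where, for $|w|\le\rho$,
\[
\Phi_0(w)=J(w),\qquad\Phi_{j+1}(w)=\sum_{w_1,w_1'}J(w+w_1)\,\kappa(w_1,w_1')\,\Phi_j(w_1').
\]

Put $\sigma=\mathfrak a/(4\mathfrak A)$, which lies in $(0,1/4]$ by Lemma~\ref{lem:response}. We have $\sum|\kappa|\le\mathfrak A$, and $\sum\kappa\to\mathfrak a$ as $M\to\infty$. Using \eqref{eq:J}, fix $M$ so large that
\[
\sum\kappa\ge\tfrac34\mathfrak a,\qquad\sup_{|w|\le2\rho}|J(w)-1|\le\sigma^2,\qquad\Xi>4/\mathfrak a^2.
\]
We claim that there are numbers $\varphi_j\ge(\mathfrak a/2)^j$ with $|\Phi_j-\varphi_j|\le\sigma\varphi_j$. Take $\varphi_0=1$. Given $\varphi_j$, set $\varphi_{j+1}=\sum\kappa(w_1,w_1')\Phi_j(w_1')$. Then
\[
\varphi_{j+1}\ge(\tfrac34\mathfrak a-\sigma\mathfrak A)\varphi_j=\tfrac12\mathfrak a\,\varphi_j,
\qquad
|\Phi_{j+1}-\varphi_{j+1}|\le2\sigma^2\mathfrak A\,\varphi_j\le\sigma\varphi_{j+1},
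\]
which proves the claim. Consequently $\Theta_N\ge\frac12(\mathfrak a/2)^N$ for every $N$. Since $\mathfrak a/2>\Xi^{-1/2}$, this contradicts \eqref{eq:upper} for large $N$. \qed

\end{document}
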